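\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumitem,geometry}
\usepackage[colorlinks=true]{hyperref}
\setenumerate{leftmargin=*,label=\textup{(\arabic*)}}
\setitemize{leftmargin=*}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rmk}{Remark}
\newtheorem*{ex}{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ccat}{\mathscr{C}}
\newcommand{\Dcat}{\mathscr{D}}
\newcommand{\fuse}{\boxtimes}
\newcommand{\iop}{\mathcal{Y}}
\newcommand{\wun}{\mathbf{1}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\opp}{\mathrm{opp}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
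\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title[Invertible dualising objects and rigidity]{Invertible dualising objects and rigidity \\ for representation categories of vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Allen, Lentner, Schweigert and Wood showed that a braided tensor category of modules over a vertex operator algebra $V$ is a ribbon Grothendieck-Verdier category, provided it is closed under contragredients. We strengthen this theorem for simple $V$. If $V$ is $C_2$-cofinite, we prove that the dualising object $V'$ is invertible and that the category of $V$-modules is rigid. Neither self-duality, nor rationality, nor positivity of the grading is assumed.

For any simple $V$ with invertible $V'$, for instance any self-dual one, we prove that the modules which are $C_1$-cofinite together with their contragredients form an abelian, rigid, ribbon Grothendieck-Verdier category. If this category contains the simple $C_1$-cofinite modules, then it contains all $C_1$-cofinite modules, and these have finite length. This applies, at every non-critical level, to simple affine vertex operator algebras and to the simple principal $W$-algebras whose Weyl group contains $-1$.
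\end{abstract}

\maketitle

\section{Introduction}

The modules of a vertex operator algebra $V$ admit two basic operations, the tensor product $X\fuse W$ and the contragredient $X'$. Allen, Lentner, Schweigert and Wood identified the structure which relates them \cite[Theorem 2.12]{ALSW}. If a category of modules contains $V$, carries the braided tensor structure of Huang, Lepowsky and Zhang \cite{HLZ} and is closed under contragredients, then it is a ribbon Grothendieck-Verdier category with dualising object $V'$.

This theorem leaves two questions open. The first is how to find a category satisfying its hypotheses. Huang \cite{Hu25} proved that the $C_1$-cofinite modules of any vertex operator algebra form a braided monoidal category $\Ccat$. However, $\Ccat$ is not known to be abelian in general \cite{MN}, and closure under contragredients has been established through a detailed study of Verma type modules, as in \cite{CJORY,CY}. The second question is when Grothendieck-Verdier duality comes from rigidity. It does not for the triplet algebra $\mathcal{W}_{2,3}$ \cite{GRW}, which is not simple.

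There has been much recent progress on the second question. Etingof and Penneys \cite{EP} showed that non-negligible objects of moderate growth in a braided category are rigid. McRae \cite{McR26} extended their method to negligible objects. He deduced that $\Ccat$ is rigid if $V$ is simple, $V\cong V'$ and $\Ccat$ is closed under contragredients, and that $\Ccat$ is modular if $V$ is simple, non-negatively graded, $C_2$-cofinite and $V\cong V'$. Self-duality excludes the case which motivated \cite{ALSW}, and it fails already for lattice theories with a shifted conformal vector \cite{DMshift}. Wang and Yang \cite{WY} proved that $V'$ is invertible and $\Ccat$ is rigid for simple $C_2$-cofinite $V$ without assuming self-duality, but under a modular invariance hypothesis, which they show to be equivalent to rationality.

The purpose of this paper is to remove the hypothesis of closure under contragredients and, for $C_2$-cofinite $V$, the hypotheses of self-duality and rationality. Section \ref{sec:setting} collects the notions and results that we use. In Section \ref{sec:c1} we let $V$ be simple with $V'$ an invertible object of $\Ccat$, which holds trivially if $V\cong V'$, and prove the following.
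\begin{itemize}
\item By Theorem \ref{thm:main}, a module $X\in\Ccat$ is rigid if and only if $X'\in\Ccat$. These modules form an abelian, rigid, ribbon Grothendieck-Verdier category $\Dcat$. Closure under tensor products, kernels and cokernels is part of the conclusion, and $\Dcat$ contains every category of $C_1$-cofinite modules to which \cite[Theorem 2.12]{ALSW} applies.
\item By Theorem \ref{thm:length}, $\Dcat=\Ccat$ as soon as $\Dcat$ contains the simple modules in $\Ccat$. Every $X\in\Ccat$ then has length at most $6\,(\dim X/C_1(X))^4$. Corollary \ref{cor:examples} applies this to affine vertex operator algebras and $W$-algebras.
\end{itemize}
In Section \ref{sec:c2} we show that the hypothesis on $V'$ is automatic in the $C_2$-cofinite case.
\begin{itemize}
\item By Theorem \ref{thm:c2}, for every simple $C_2$-cofinite vertex operator algebra, $V'$ is invertible and the category of modules is rigid.
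\end{itemize}

Our results concern modules with finite dimensional weight spaces, and so do not cover all the group graded modules allowed in \cite{ALSW}. We do not decide whether $\Dcat=\Ccat$ always holds in the setting of Section \ref{sec:c1}, and we do not address non-degeneracy of the braiding.

\section{The categorical setting}\label{sec:setting}

In this section we fix conventions and recall the results on which we build. We refer to \cite{EGNO} for tensor categories and to \cite{FHL,LL} for vertex operator algebras. Associativity and unit isomorphisms are usually suppressed, identity morphisms are written $1$, and the braiding is written $c$.

\subsection{Grothendieck-Verdier duality and rigidity}

\begin{defn}
A \emph{Grothendieck-Verdier category} \cite{BD} is a monoidal category with an object $K$, an anti-equivalence $D$ and natural isomorphisms $\Hom(Z\otimes X,K)\cong\Hom(Z,DX)$. It is \emph{ribbon} if it is braided and has a twist $\theta$ with $D(\theta_X)=\theta_{DX}$.

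An object $X$ of a braided category with unit $I$ is \emph{rigid} if there are an object $X^*$ and morphisms $e:X^*\otimes X\to I$ and $i:I\to X\otimes X^*$ with $(1\otimes e)(i\otimes1)=1_X$ and $(e\otimes 1)(1\otimes i)=1_{X^*}$. It is \emph{invertible} if $X\otimes W\cong I$ for some $W$.
\end{defn}

In a braided category the rigid objects are closed under tensor products and duals. Tensoring with a rigid object $X$ has both adjoints, and $\Hom(Z\otimes X,W)\cong\Hom(Z,W\otimes X^*)$.

\begin{ex}
Consider finite dimensional graded vector spaces concentrated in degrees $0$ and $1$, with the tensor product that discards degree $2$. Let $K$ be the line in degree $1$ and $(DX)_j=X_{1-j}^*$. This is a finite semisimple ribbon Grothendieck-Verdier category with simple unit. It is not rigid, because $K\otimes K=0$. Theorem \ref{thm:c2} therefore does not follow from these categorical properties alone.
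\end{ex}

\subsection{Categories of $C_1$-cofinite modules}

A vertex operator algebra $V=\bigoplus_{n\in\ZZ}V_n$ has finite dimensional weight spaces, which vanish for $n\ll0$. Negative weights are allowed. A \emph{module} is a weak module $M=\bigoplus_{h\in\CC}M_h$ whose generalised $L_0$ eigenspaces $M_h$ are finite dimensional and vanish for $\operatorname{Re}h\ll0$. The contragredient $M'=\bigoplus_hM_h^*$ carries the transpose of the opposed field map
\begin{equation}\label{eq:opp}
Y_M^{\opp}(v,z)=Y_M\bigl(\ee^{zL_1}(-z^{-2})^{L_0}v,z^{-1}\bigr).
\end{equation}
The functor $M\mapsto M'$ is exact and $M''\cong M$. We write $K=V'$ throughout. Intertwining operators may be logarithmic. Their \emph{image} is the submodule spanned by their coefficients.

\begin{defn}
For a module $M$, let
\[
C_1(M)=\spn\{v_{-1}m: v\in V_n,\ n>0,\ m\in M\},\qquad d(M)=\dim M/C_1(M).
\]
Let $\Ccat$ be the category of \emph{$C_1$-cofinite} modules, that is, those with $d(M)<\infty$. Let $\Dcat$ be the full subcategory of those $M\in\Ccat$ with $M'\in\Ccat$.
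\end{defn}

The functor $M\mapsto M/C_1(M)$ is right exact. Hence $\Ccat$ is closed under quotients, and both $\Ccat$ and $\Dcat$ are closed under extensions. By induction on weights, any graded complement of $C_1(M)$ generates $M$. So $d(M)\geq1$ for $M\neq0$, and the objects of $\Ccat$ are finitely generated. Further, $V\in\Ccat$, because $v=v_{-1}\wun$.

The next inequality goes back to Nahm \cite{Nahm}; see also \cite{Miy,Hu25}. We include the short proof.

\begin{lem}\label{lem:nahm}
Let $W,X\in\Ccat$ and let $\iop$ be an intertwining operator of type $\binom{M}{W,\,X}$ with image $M$. Then $d(M)\leq d(W)d(X)$.
\end{lem}
\begin{proof}
For $\phi\in M'$ vanishing on $C_1(M)$, the series $\langle\phi,\iop(w,z)x\rangle$ is a finite linear combination of terms $z^r(\log z)^k$. Let $\beta_\phi(w,x)$ be its value at $z=1$, $\log z=0$. If $\wt v>0$, then $v_{-k}M\subset C_1(M)$ for all $k\geq1$, so the Jacobi identity gives
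\[
\beta_\phi(v_{-1}w,x)=\sum_{k\geq0}\beta_\phi(w,v_kx),\qquad
\beta_\phi(w,v_{-1}x)=-\sum_{k\geq0}(-1)^k\beta_\phi(v_kw,x).
\]
The arguments on the right have smaller total weight. Hence $\beta_\phi$ is determined by its restriction to graded complements of $C_1(W)$ and $C_1(X)$. If $\beta_\phi=0$, then all derivatives of $\langle\phi,\iop(w,z)x\rangle$ vanish at $z=1$ by the $L_{-1}$ derivative property, and so $\phi=0$.
\end{proof}

\begin{thm}[Huang {\cite[Theorem 1.2]{Hu25}}]\label{thm:huang}
For any $V$, the category $\Ccat$ carries the braided monoidal structure of \cite{HLZ}, with unit $V$ and twist $\ee^{2\pi\mathrm{i}L_0}$. In particular, for $W,X\in\Ccat$ there is an intertwining operator $\iop_{W,X}$ of type $\binom{W\fuse X}{W,\,X}$, natural in $W$ and $X$, such that $f\mapsto f\circ\iop_{W,X}$ identifies $\Hom(W\fuse X,M)$ with the intertwining operators of type $\binom{M}{W,\,X}$, for all $M\in\Ccat$. The unit isomorphisms are given by
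\begin{equation}\label{eq:units}
\iop_{V,X}(v,z)x\mapsto Y_X(v,z)x,\qquad \iop_{X,V}(x,z)v\mapsto\ee^{zL_{-1}}Y_X(v,-z)x .
\end{equation}
\end{thm}

Since $\Ccat$ is closed under quotients, the image of $\iop_{W,X}$ is all of $W\fuse X$. Tensor products of surjections are therefore surjective. By Lemma \ref{lem:nahm}, the universal property holds for every module $M$, whether or not it lies in $\Ccat$.

\begin{thm}[Allen-Lentner-Schweigert-Wood {\cite[Theorem 2.12]{ALSW}}]\label{thm:alsw}
A full subcategory of $\Ccat$ which contains $V$ and is closed under tensor products and contragredients is a ribbon Grothendieck-Verdier category, with dualising object $K$, dualising functor $X\mapsto X'$ and twist $\ee^{2\pi\mathrm{i}L_0}$.
\end{thm}

The proof rests on the natural bijection between intertwining operators of types $\binom{V'}{Z,\,X}$ and $\binom{X'}{Z,\,V}$ \cite[Part II, Proposition 3.46]{HLZ}. Even when $K$ or $X'$ is not in $\Ccat$, this bijection gives an isomorphism
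\begin{equation}\label{eq:gv}
\Hom(Z\fuse X,K)\cong\Hom(Z,X'),
\end{equation}
natural in $Z,X\in\Ccat$.

\begin{defn}
A \emph{pairing} is a morphism $e:W\fuse X\to M$ in $\Ccat$. Its \emph{radical in $X$} is the set of $x\in X$ with $e(\iop_{W,X}(w,z)x)=0$ for all $w\in W$. The pairing is \emph{non-degenerate in $X$} if this radical is zero. The same terms are used for $W$.
\end{defn}

Radicals are submodules, by the Jacobi identity. They need not lie in $\Ccat$, but the quotients by them do. Thus a submodule $N\subset X$ lies in the radical if and only if $e$ factors through $W\fuse(X/N)$. If $e$ is non-degenerate in $X$ and $h:Z\to X$ is a morphism in $\Ccat$, then $e(1\fuse h)=0$ implies $h=0$. The same statements hold for $W$.

\begin{lem}\label{lem:nondeg}
Let $X\in\Ccat$.
\begin{enumerate}
\item If $K\in\Ccat$, then a pairing $Z\fuse X\to K$ is non-degenerate in $X$ if and only if the corresponding map $Z\to X'$ is surjective.
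\item If $X$ is rigid, then its evaluation is non-degenerate in $X$.
\item If $L\in\Ccat$ is invertible, then $e:W\fuse X\to M$ is non-degenerate in $X$ if and only if $1_L\fuse e:(L\fuse W)\fuse X\to L\fuse M$ is.
\end{enumerate}
\end{lem}
\begin{proof}
By naturality of \eqref{eq:gv}, a pairing factors through $Z\fuse(X/N)$ if and only if the image of $Z\to X'$ lies in $(X/N)'$. Every submodule of $X'$ has this form, which proves (1). If the evaluation $e$ factors through $X^*\fuse(X/N)$, then $1_X=(1\fuse e)(i\fuse1)$ factors through $X\to X/N$, which proves (2). Part (3) holds because $L\fuse-$ is fully faithful.
\end{proof}

\section{Duality for $C_1$-cofinite modules}\label{sec:c1}

From now on $V$ is simple. Then $K$ is simple too, and every non-zero morphism to $V$ is surjective. The main difficulty in this section is that $\Ccat$ is not known to contain kernels or contragredients. We shall produce the modules we need as quotients of tensor products.

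\subsection{A relation among braids}

We write $X^n$ for the $n$th tensor power of $X$. The braid group $\Br_n$ acts on $X^n$, with the generator $\sigma_j$ acting as $c_{X,X}$ on the factors $j$ and $j+1$, and with $\Br_{n-1}\subset\Br_n$ acting on the first $n-1$ factors. A pairing $e:W\fuse X\to V$ defines nested pairings $e_n:W^n\fuse X^n\to V$ by
\[
e_0=1_V,\qquad e_n=e\,(1_W\fuse e_{n-1}\fuse1_X).
\]

The idea of testing $n!$ braids for linear independence is due to Etingof and Penneys \cite{EP}. Its use with $\Hom(W^n\fuse X^n,V)$, and the exponential bound on this space, are due to McRae \cite{McR26}. Those papers show that the braids are independent when $X$ is not rigid, and \cite{McR26} does so using a kernel in an abelian category. We instead keep a minimal linear relation and use it to construct morphisms.

\begin{lem}\label{lem:relation}
Let $X\neq0$ and let $e:W\fuse X\to V$ be non-degenerate in $X$. Then there are $n\geq2$ and an element
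\begin{equation}\label{eq:r}
r=g-\sum_a u_a\sigma_{n-1}v_a\in\CC[\Br_n],\qquad g,u_a,v_a\in\CC[\Br_{n-1}],
\end{equation}
such that $\pi=e_{n-1}(1\fuse g):W^{n-1}\fuse X^{n-1}\to V$ is surjective and
\begin{equation}\label{eq:relation}
(e_{n-1}\fuse1_X)(1_{W^{n-1}}\fuse r)=0 .
\end{equation}
\end{lem}
\begin{proof}
Since $V$ is simple, $m$ linearly independent morphisms $Z\to V$ define a surjection $Z\to V^{\oplus m}$, so that $m\leq d(Z)$. By Lemma \ref{lem:nahm},
\[
\dim\Hom(W^n\fuse X^n,V)\leq\bigl(d(W)d(X)\bigr)^n .
\]
This also bounds the codimension of the right ideal $J_n=\{b\in\CC[\Br_n]:e_n(1\fuse b)=0\}$.

In $\Br_n$ put $\tau_j=\sigma_{n-1}\sigma_{n-2}\cdots\sigma_j$ for $j<n$, and $\tau_n=1$. Define $\Sigma_1=\{1\}$ and $\Sigma_n=\bigcup_{j=1}^n\Sigma_{n-1}\tau_j$. The set $\Sigma_n$ maps bijectively onto the symmetric group, so it has $n!$ elements and is linearly dependent modulo $J_n$ for large $n$. Take the least such $n$. Then $n\geq2$, because $e\neq0$. Write a dependence as $\sum_{j\leq k}g_j\tau_j\in J_n$, with $g_j\in\spn\Sigma_{n-1}$ and $g_k\neq0$. By minimality, $g=g_k$ does not lie in $J_{n-1}$, so $\pi$ is surjective.

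The braid relations give $\tau_j\sigma_l=\sigma_{l-1}\tau_j$ for $j<l<n$. Hence
\[
\tau_j\tau_k^{-1}\in\Br_{n-1}\tau_j\subset\Br_{n-1}\sigma_{n-1}\Br_{n-1}\qquad\text{for }j<k .
\]
So $r=\sum_{j\leq k}g_j\tau_j\tau_k^{-1}$ has the form \eqref{eq:r}, and it lies in $J_n$. If $h$ denotes the left-hand side of \eqref{eq:relation}, then $e(1_W\fuse h)=e_n(1\fuse r)=0$. Non-degeneracy gives $h=0$.
\end{proof}

\begin{prop}\label{prop:rigid}
A module $X\in\Ccat$ is rigid if and only if there is a pairing $e:W\fuse X\to V$, with $W\in\Ccat$, which is non-degenerate in $X$.
\end{prop}
\begin{proof}
The condition is necessary by Lemma \ref{lem:nondeg}(2). For the converse we may assume $X\neq0$. After replacing $W$ by its quotient by the radical, we may also assume that $e$ is non-degenerate in $W$.

We first record how crossings move past $e$. For any $Z\in\Ccat$, the hexagon identities and the naturality of $c$ with respect to $e$ give the following equalities of morphisms $W\fuse Z\fuse X\to Z$:
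\begin{equation}\label{eq:slide}
\begin{aligned}
(e\fuse1_Z)(1_W\fuse c_{Z,X})&=(1_Z\fuse e)(c_{Z,W}^{-1}\fuse1_X),\\
(1_Z\fuse e)(c_{W,Z}\fuse1_X)&=(e\fuse1_Z)(1_W\fuse c_{X,Z}^{-1}).
\end{aligned}
\end{equation}
It follows that $e_2(1\fuse c_{X,X})$ and $e_2(c_{W,W}\fuse1)$ both equal $(e\fuse e)(1\fuse c_{X,W}^{-1}\fuse1)$. Hence $e_m(1\fuse\sigma_j^{\pm1})=e_m(\sigma_{m-j}^{\pm1}\fuse1)$, and for each $u\in\CC[\Br_m]$ there is $\bar u\in\CC[\Br_m]$ with $e_m(1\fuse u)=e_m(\bar u\fuse1)$.

Take $n$, $r$ and $\pi$ from Lemma \ref{lem:relation} and put $P=W^{n-1}\fuse X^{n-1}$. By the previous paragraph,
\[
e_{n-1}(1\fuse u_a)=e(\psi_a\fuse1_X),\qquad\text{where}\quad
\psi_a=(1_W\fuse e_{n-2})(\bar u_a\fuse1):W^{n-1}\fuse X^{n-2}\to W .
\]
Therefore
\[
(e_{n-1}\fuse1_X)(1\fuse u_a\sigma_{n-1}v_a)=(e\fuse1_X)(1_W\fuse c_{X,X})(\psi_a\fuse1_{X^2})(1\fuse v_a\fuse1_X).
\]
Define $\gamma=\sum_a c_{X,W}^{-1}(\psi_a\fuse1_X)(1\fuse v_a):P\to X\fuse W$. By the first line of \eqref{eq:slide} with $Z=X$, the relation \eqref{eq:relation} becomes
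\begin{equation}\label{eq:zig}
(1_X\fuse e)(\gamma\fuse1_X)=\pi\fuse1_X .
\end{equation}
We also have
\begin{equation}\label{eq:zag}
(e\fuse1_W)(1_W\fuse\gamma)=1_W\fuse\pi .
\end{equation}
Indeed, by \eqref{eq:zig} the two sides agree after applying $h\mapsto e(h\fuse1_X)$, and $e$ is non-degenerate in $W$.

It remains to show that $\gamma$ factors through $\pi$. The morphism $(1_X\fuse e\fuse1_W)(\gamma\fuse\gamma)$ equals $\pi\fuse\gamma$ by \eqref{eq:zig}, and $\gamma\fuse\pi$ by \eqref{eq:zag}. By \eqref{eq:units} this means that
\[
Y(\pi(p),z)\gamma(\tilde p)=\ee^{zL_{-1}}Y(\pi(\tilde p),-z)\gamma(p),\qquad p,\tilde p\in P .
\]
Choosing $\tilde p$ with $\pi(\tilde p)=\wun$, we see that $\pi(p)=0$ implies $\gamma(p)=0$. Hence $\gamma=i\pi$ for some $i:V\to X\fuse W$. Cancelling the surjections $\pi\fuse1_X$ and $1_W\fuse\pi$ in \eqref{eq:zig} and \eqref{eq:zag} shows that $(W,e,i)$ is a dual of $X$.
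\end{proof}

The same relation also produces kernels.

\begin{prop}\label{prop:kernel}
Let $f:M\to X$ be a surjection in $\Ccat$ with $X$ rigid. Then $\ker f$ is $C_1$-cofinite.
\end{prop}
\begin{proof}
We may assume $X\neq0$. Apply Lemma \ref{lem:relation} to the evaluation $e:W\fuse X\to V$, where $W=X^*$. Letting $r$ act on $M^n$, define
\[
\kappa=(e_{n-1}\fuse1_M)\,(1\fuse f^{\fuse(n-1)}\fuse1_M)\,(1\fuse r):W^{n-1}\fuse M^n\to M .
\]
The morphism $f^{\fuse n}$ commutes with the braid group actions, so $f\kappa=0$ by \eqref{eq:relation}.

Put $\tilde P=W^{n-1}\fuse M^{n-1}$. The term $g$ of $r$ contributes $\tilde\pi\fuse1_M$ to $\kappa$, where $\tilde\pi=\pi(1\fuse f^{\fuse(n-1)}):\tilde P\to V$ is surjective. The contribution of each term $u_a\sigma_{n-1}v_a$ factors through $1_{\tilde P}\fuse f$, because $(f\fuse1_M)c_{M,M}=c_{M,X}(1_M\fuse f)$. So if $\tilde\pi(p)=\wun$ and $m\in\ker f$, then
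\[
\kappa\bigl(\iop_{\tilde P,M}(p,z)m\bigr)=Y_M(\wun,z)m=m .
\]
Thus $\ker f$ is the image of $\kappa$, and hence a quotient of an object of $\Ccat$.
\end{proof}

\subsection{The category of rigid modules}

We can now prove our first main result. For finite categories, a criterion corresponding to the implication from (1) to (2) below appears in \cite[Section 3]{WY}.

\begin{thm}\label{thm:main}
Let $V$ be a simple vertex operator algebra such that $K=V'$ is $C_1$-cofinite. The following conditions are equivalent, and they hold if $K\cong V$.
\begin{enumerate}
\item There is a non-zero morphism $W\fuse K\to V$ for some $W\in\Ccat$.
\item The module $K$ is invertible in $\Ccat$.
\item The rigid objects of $\Ccat$ are exactly the objects of $\Dcat$.
\end{enumerate}
If they hold, then $\Dcat$ is closed under kernels, cokernels, extensions, tensor products and contragredients. It is an abelian, rigid, ribbon Grothendieck-Verdier category with dualising object $K$ and twist $\ee^{2\pi\mathrm{i}L_0}$, and there is a natural isomorphism
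\begin{equation}\label{eq:duals}
X'\cong K\fuse X^*,\qquad X\in\Dcat .
\end{equation}
In particular, $\Dcat$ is a ribbon category for every simple self-dual $V$.
\end{thm}
\begin{proof}
Assume (1). Since $K$ is simple, the given pairing is non-degenerate in $K$, so $K$ is rigid by Proposition \ref{prop:rigid}. By \eqref{eq:gv},
\[
\Hom(Z,K\fuse K^*)\cong\Hom(Z\fuse K,K)\cong\Hom(Z,V),
\]
naturally in $Z\in\Ccat$. Yoneda's Lemma gives $K\fuse K^*\cong V$, which is (2).

Assume (2), and let $K^{-1}$ be an inverse of $K$. If $X\in\Dcat$, then $1_{X'}$ corresponds to a pairing $X'\fuse X\to K$, and hence gives a pairing $(K^{-1}\fuse X')\fuse X\to V$. Both are non-degenerate in $X$ by Lemma \ref{lem:nondeg}, so $X$ is rigid by Proposition \ref{prop:rigid}. Conversely, let $X$ be rigid with evaluation $e$. By Lemma \ref{lem:nondeg}, the pairing $1_K\fuse e$ is non-degenerate in $X$ and corresponds to a surjection $K\fuse X^*\to X'$. Hence $X'\in\Ccat$, which proves (3). Both sides of \eqref{eq:duals} now represent the functor $\Hom(-\fuse X,K)$ on $\Ccat$, so they are naturally isomorphic.

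Assume (3). Then $K\in\Dcat$ is rigid, and its evaluation is non-zero. This is (1).

Now suppose that the conditions hold. The category $\Dcat$ contains $V$ and is closed under contragredients and extensions. By (3) it is closed under tensor products and duals. Let $f:M\to X$ be a morphism in $\Dcat$ with image $I$. Then $I$ is a quotient of $M$ and $I'$ is a quotient of $X'$, so $I$ lies in $\Dcat$ and is rigid. Hence $\ker f\in\Ccat$ by Proposition \ref{prop:kernel}. Since $(\ker f)'$ is a quotient of $M'$, we have $\ker f\in\Dcat$. The cokernel of $f$ is $(\ker f')'$, so it lies in $\Dcat$ too. Thus $\Dcat$ is abelian, and Theorem \ref{thm:alsw} applies to it. If $K\cong V$, then \eqref{eq:duals} turns the identity $\theta_{X'}=(\theta_X)'$ into $\theta_{X^*}=(\theta_X)^*$.
\end{proof}

\subsection{Lengths of modules}

To compare $\Dcat$ with $\Ccat$ we bound the length of a filtration of $X$ in terms of $d(X)$. Letting permutations act on the associated graded object of $X^n$ is a familiar device for symmetric tensor categories; compare \cite[Section 4]{CEO}. For braid groups we need the following observation.

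\begin{lem}\label{lem:induced}
Let $H$ be a normal subgroup of finite index in a group $G$, and let $E\neq0$ be a finite dimensional complex representation of $H$. If all composition factors of $\Ind_H^GE$ have dimension at most $N$, then every irreducible representation $\rho$ of $G/H$ has dimension at most $N^2$.
\end{lem}
\begin{proof}
Let $S$ be a composition factor of $\Ind_H^GE$ and let $T$ be a simple quotient of $S\otimes\rho$. Since $H$ acts trivially on $\rho$, the representation $(\Ind_H^GE)\otimes\rho\cong\Ind_H^G(E\otimes\rho)$ is a direct sum of copies of $\Ind_H^GE$. So $T$ is also a composition factor of $\Ind_H^GE$. The non-zero map $\rho\to S^*\otimes T$ is injective.
\end{proof}

\begin{prop}\label{prop:length}
Suppose that $K$ is an invertible object of $\Ccat$. If $0=X_0\subsetneq X_1\subsetneq\dots\subsetneq X_n=X$ is a chain of modules in $\Dcat$, then $n\leq6\,d(X)^4$.
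\end{prop}
\begin{proof}
We may assume $n\geq2$. The group $\Br_n$ acts on $M=X^n$ by module automorphisms, so it preserves each weight space and commutes with the modes $v_{-1}$. The space $C_1(M)_h$ is a sum of equivariant images $v_{-1}M_{h-k}$ with $k\geq1$. By induction on $\operatorname{Re}h$, every $\Br_n$ composition factor of $M_h$ occurs in $M/C_1(M)$. It therefore has dimension at most $d(X)^n$, by Lemma \ref{lem:nahm}.

By Theorem \ref{thm:main}, the modules $Z_j=X_j/X_{j-1}$ lie in $\Dcat$, and the tensor product on $\Dcat$ is exact in each variable. The evaluations of the $Z_j$ are surjective, so their tensor product is too. Hence $Z_1\fuse\dots\fuse Z_n\neq0$. Let $E$ be a non-zero weight space of this module, of weight $h$.

Filter $M$ by the $\Br_n$ stable submodules $\sum_{j_1+\dots+j_n\leq p}X_{j_1}\fuse\dots\fuse X_{j_n}$. Exactness and the naturality of $c$ identify the associated graded module, equivariantly, with $(Z_1\oplus\dots\oplus Z_n)^n$. This has the $\Br_n$ stable summand
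\[
\bigoplus_{s\in S_n}Z_{s(1)}\fuse\dots\fuse Z_{s(n)} .
\]
The group $\Br_n$ permutes these $n!$ terms transitively, with stabiliser the pure braid group $H$. So $\Ind_H^{\Br_n}E$ is a subquotient of $M_h$. By Lemma \ref{lem:induced}, every irreducible representation of $S_n$ has dimension at most $d(X)^{2n}$. There are at most $2^n$ of them, so
\[
(n/\ee)^n\leq n!\leq2^nd(X)^{4n}.
\]
The claim follows, as $2\ee<6$.
\end{proof}

\begin{thm}\label{thm:length}
Let $V$ be a simple vertex operator algebra such that $V'$ is an invertible object of $\Ccat$. Suppose that the contragredient of every simple $C_1$-cofinite module is $C_1$-cofinite. Then $\Ccat=\Dcat$, so $\Ccat$ is an abelian, rigid, ribbon Grothendieck-Verdier category. Every $X\in\Ccat$ has length at most $6\,d(X)^4$ as a $V$-module.
\end{thm}
\begin{proof}
Let $X\in\Ccat$ and put $N_0=X$. Suppose that $N_j\in\Ccat$ has been constructed and is non-zero. Being finitely generated, it has a maximal proper submodule $N_{j+1}$. The simple module $N_j/N_{j+1}$ lies in $\Ccat$, hence in $\Dcat$, and is therefore rigid. So $N_{j+1}\in\Ccat$ by Proposition \ref{prop:kernel}, and the construction can be repeated.

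After $n$ steps, the modules $N_j/N_n$ form a strict chain of length $n$. They lie in $\Dcat$, since $\Dcat$ is closed under extensions. Proposition \ref{prop:length} gives $n\leq6\,d(X/N_n)^4\leq6\,d(X)^4$. The construction therefore reaches $N_n=0$ within this many steps. It yields a composition series of $X$ and shows that $X\in\Dcat$.
\end{proof}

\subsection{Affine vertex operator algebras and $W$-algebras}

The hypothesis of Theorem \ref{thm:length} can often be checked without classifying the simple $C_1$-cofinite modules.

\begin{cor}\label{cor:examples}
Let $\mathfrak g$ be a simple Lie algebra and $k\neq-h^\vee$. In each of the following cases, the $C_1$-cofinite $V$-modules have finite length and form an abelian ribbon category, with duals given by contragredients.
\begin{enumerate}
\item $V$ is the simple affine vertex operator algebra $L_k(\mathfrak g)$.
\item $V$ is the simple principal $W$-algebra $W_k(\mathfrak g)$, and the Weyl group of $\mathfrak g$ contains $-1$. That is, $\mathfrak g$ has type $A_1$, $B_n$, $C_n$, $D_{2n}$, $E_7$, $E_8$, $F_4$ or $G_2$.
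\end{enumerate}
\end{cor}
\begin{proof}
In both cases $V$ is non-negatively graded, $V_0=\CC\wun$ and $L_1V_1=0$. Hence $V\cong V'$ \cite{Li94}. We check the remaining hypothesis of Theorem \ref{thm:length}. Let $M$ be a simple module with lowest weight space $E$.

In case (1), $M$ is spanned by products of negative modes of vectors in $V_1$ applied to $E$. So $M=E+C_1(M)$, and all simple modules are $C_1$-cofinite.

In case (2), $V$ is strongly generated by vectors whose weights are the degrees of the Weyl group \cite[Chapter 15]{FBZ}, and these are all even. The generators can be taken quasi-primary, because $V_n=(V_n\cap\ker L_1)+L_{-1}V_{n-1}$ for $n\geq2$. Their classes generate the Zhu algebra. This algebra is a quotient of the centre of $U(\mathfrak g)$ \cite{Ara}, so it is commutative and $\dim E=1$. By \eqref{eq:opp}, the zero mode of a quasi-primary vector of even weight acts on $E$ and on $E^*\subset M'$ by the same scalar. Zhu's correspondence \cite{Zhu} gives $M'\cong M$.
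\end{proof}

\begin{rmk}
For $k+h^\vee\notin\mathbb{Q}_{\geq0}$, case (1) is contained in \cite{McR26}, where rigidity and semisimplicity at the remaining non-critical levels are announced. That paper also covers case (2) in type $A_1$. For simply laced $\mathfrak g$ at irrational levels, see \cite{CDN}.
\end{rmk}

\section{The dualising object of a $C_2$-cofinite vertex operator algebra}\label{sec:c2}

In this final section $V$ is simple and $C_2$-cofinite. That is, $\dim V/C_2(V)<\infty$, where $C_k(V)=\spn\{u_{-k}v:u,v\in V\}$ for $k\geq2$. We use the following description of the modules. For non-negatively graded $V$ it is well known, see \cite{Hu09} and \cite[Proposition 2.11]{McR21}, so \cite{WY} is needed only to allow negative weights.

\begin{thm}[Wang-Yang {\cite[Section 3]{WY}}]\label{thm:finite}
The modules of a simple $C_2$-cofinite vertex operator algebra are exactly its finitely generated weak modules. They are $C_1$-cofinite and form a finite abelian category.
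\end{thm}

Thus $\Ccat=\Dcat$ is the category of all modules, and it contains every simple weak module.

\begin{thm}\label{thm:c2}
Let $V$ be a simple $C_2$-cofinite vertex operator algebra. Then $V'$ is invertible and the category of $V$-modules is rigid, with $X^*\cong(V')^{-1}\fuse X'$. It is therefore a braided finite tensor category.
\end{thm}

The point is to show that $K\fuse K\neq0$. The model is the Feigin-Fuchs boson of \cite{ALSW}, for which $K$ is generated by a vector $w$ with $L_{-1}w=a_{-1}w$ for some $a\in V_1$. We find such a vector in general and use it to express $K$ as a twist of $V$.

This outline is shared with \cite[Section 6]{WY}. There, a functional $f$ vanishing on $C_2(V)$ and the form $f(a_1b)$ give a vector in $V_1$, and a creation argument in $K$ removes the monodromy of the resulting twist. The obstruction to finding the vector is shown in \cite{WY} to vanish by means of the modular invariance hypothesis. The essential new step here is Proposition \ref{prop:trace}, which requires no such hypothesis. We also construct the twist differently, from a differential equation.

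\subsection{A bilinear form in weight one}

\begin{lem}\label{lem:eps}
There is $\eps\in V_0^*\subset K$ with $\eps(\wun)=1$ and
\begin{equation}\label{eq:eps}
\eps(u_nv)=\delta_{n,-1}\,\eps(u)\eps(v),\qquad u,v\in V,\ n\leq0 .
\end{equation}
\end{lem}
\begin{proof}
We first check that $V\neq C_2(V)$, following \cite{Li05}. The spaces $C_k(V)$ decrease with $k$ and are preserved by the modes $u_n$ with $n\leq0$. For $k\geq2$, the identity
\[
(u_{-1}v)_{1-2k}=\sum_{j\geq0}\bigl(u_{-1-j}v_{1-2k+j}+v_{-2k-j}u_j\bigr)
\]
therefore shows that $u_{-k}v_{-k}V\subset C_{k+1}(V)$. So $V=C_2(V)$ would imply $V=C_k(V)$ for all $k$. This is impossible, since the lowest weight of $C_k(V)$ tends to infinity with $k$.

Thus $V/C_2(V)$ is a non-zero, finite dimensional, graded Poisson algebra, with product $u_{-1}v$ and bracket $u_0v$ \cite{Zhu}. Let $\eps$ be a unital algebra homomorphism from it to $\CC$. Homogeneous elements of non-zero weight are nilpotent, so $\eps\in V_0^*$. A derivation of a finite dimensional commutative $\CC$-algebra takes values in the nilradical, so $\eps(u_0v)=0$. The other cases of \eqref{eq:eps} hold by construction.
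\end{proof}

Fix such an $\eps$. Since $L_{-1}v=v_{-2}\wun$, we have $\eps\circ L_{-1}=0$. By skew symmetry, the bilinear form $(a,b)=\eps(a_1b)$ on $V_1$ is symmetric.

\begin{lem}\label{lem:radical}
If $b\in V_1$ lies in the radical of this form, then $b_0$ is nilpotent on each $V_n$.
\end{lem}
\begin{proof}
The hypothesis says that $\eps\circ b_1=0$ on $V$. Suppose that $b_0$ has an eigenvalue $\lambda\neq0$. Since $b_1$ lowers weights, $b_0+b_1$ has an eigenvector $u\neq0$ with the same eigenvalue. For $v\in V$, consider the Laurent polynomial $F_v(z)=\eps(Y(u,z)v)$. The commutator formula $[b_1,Y(u,z)]=Y((zb_0+b_1)u,z)$ gives $F_{(\lambda+b_1)v}(1)=0$. As $\lambda+b_1$ is invertible, $F_v(1)=0$ for all $v$. Further, $F_v'=-F_{L_{-1}v}$, because $\eps\circ L_{-1}=0$. Hence $F_v=0$ for all $v$.

By skew symmetry, $\eps(v_nu)=0$ for all $v$ and $n$. These vectors $v_nu$ span the submodule generated by $u$ \cite[Proposition 4.5.6]{LL}, which is $V$. This contradicts $\eps(\wun)=1$.
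\end{proof}

\subsection{Traces of zero modes}

Traces of zero modes were used to constrain $V_1$ in rational theories by Dong and Mason \cite{DMeff}, and recursions with several zero modes appear in \cite{GK}. We use all powers of one zero mode, and replace modular invariance by Krull's intersection theorem.

We recall some notation from \cite{Zhu}. The fields $Y[v,z]=Y(\ee^{zL_0}v,\ee^z-1)=\sum_nv[n]z^{-n-1}$ define a second vertex operator algebra structure on $V$, isomorphic to the first. Its translation operator is $L[-1]=L_{-1}+L_0$. Its weight spaces $V_{[n]}$ are the eigenspaces of $L[0]=L_0+\frac12L_1-\frac16L_2+\cdots$. For homogeneous $v$ put $v(n)=v_{\wt v-1+n}$, extend linearly, and write $o(v)=v(0)$. Then $o(L[-1]v)=0$, and the Jacobi identity gives
\begin{gather}
[u(n),v(m)]=\sum_{j\geq0}\frac{n^j}{j!}\,(u[j]v)(n+m),\label{eq:comm}\\
o\Bigl(u[-1]v+\tfrac12u[0]v+\sum_{j\geq2}\frac{B_j}{j!}u[j-1]v\Bigr)=o(u)o(v)+\sum_{n\geq1}\bigl(u(-n)v(n)+v(-n)u(n)\bigr),\label{eq:normal}
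\end{gather}
where the $B_j$ are the Bernoulli numbers. Put $E_j=0$ for odd $j$ and
\[
E_j=-\frac{B_j}{j!}+\frac{2}{(j-1)!}\sum_{n,l\geq1}n^{j-1}q^{nl}\qquad\text{for even }j\geq2 .
\]
The ring of quasimodular forms $Q=\CC[E_2,E_4,E_6]\subset\CC[[q]]$ is a polynomial ring, graded by weight as $Q=\bigoplus_{j\geq0}Q_j$. We have $E_j\in Q_j$, and $q\frac{d}{dq}$ maps $Q_j$ to $Q_{j+2}$ \cite{KZ}. We set $Q_j=0$ for $j<0$.

\begin{prop}\label{prop:trace}
If $b\in V_1$ and $b_0$ is nilpotent on each $V_n$, then $\eps(L_1b)=0$.
\end{prop}
\begin{proof}
There is a unique $\tilde b\in V_{[1]}$ with $\tilde b-b\in\bigoplus_{n\leq0}V_n$. By the formula for $L[0]$, its component in $V_0$ is $\frac12L_1b$. Put
\[
x=o(\tilde b),\qquad D=\tilde b[0],\qquad\mu=\tfrac12\eps(L_1b).
\]

We first show that $\mu$ is the only eigenvalue of $x$ on $V$. For homogeneous $v$, the commutator $[x,v_n]$ is $(b_0v)_n$ plus modes of vectors of weight less than $\wt v$. Weights are bounded below, so a power of $\operatorname{ad}x$ annihilates $v_n$. The generalised eigenspaces of $x$ are therefore submodules of $V$, and there is only one of them. By \eqref{eq:eps} we have $\eps\circ x=\mu\eps$, which identifies the eigenvalue. Hence the formal series
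\[
T_m(v)=\tr_V\bigl(o(v)\,x^mq^{L_0}\bigr)\in\CC((q))
\]
satisfy
\begin{equation}\label{eq:power}
T_m(\wun)=\mu^mT_0(\wun),\qquad T_0(\wun)\neq0 .
\end{equation}

Next we derive a recursion in $m$. For a weight preserving operator $A$, write $\langle A\rangle=\tr_V(A\,\ee^{tx}q^{L_0})$, a power series in $t$. By \eqref{eq:comm} we have $[x,u(n)]=(Du)(n)$. For $n\geq1$, cyclicity of the trace therefore gives
\[
\langle u(-n)v(n)\rangle=q^n\langle v(n)\,(\ee^{tD}u)(-n)\rangle,\qquad
\langle v(-n)u(n)\rangle=q^n\langle(\ee^{-tD}u)(n)\,v(-n)\rangle .
\]
Commuting the two modes and iterating, we obtain the $q$-adically convergent sums
\begin{align*}
\langle u(-n)v(n)\rangle&=-\sum_{l\geq1}q^{nl}\bigl\langle[(\ee^{ltD}u)(-n),v(n)]\bigr\rangle,\\
\langle v(-n)u(n)\rangle&=\sum_{l\geq1}q^{nl}\bigl\langle[(\ee^{-ltD}u)(n),v(-n)]\bigr\rangle .
\end{align*}
Inserting these into \eqref{eq:normal} and using \eqref{eq:comm} yields
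\begin{equation}\label{eq:master}
\langle o(u)o(v)\rangle=\bigl\langle o\bigl(u[-1]v+\tfrac12u[0]v\bigr)\bigr\rangle-\sum_{i\geq0}\sum_{j\geq1}\frac{t^i}{i!}\,G_{ij}\,\bigl\langle o\bigl((D^iu)[j-1]v\bigr)\bigr\rangle,
\end{equation}
where
\[
G_{0j}=E_j,\qquad G_{ij}=\frac{(-1)^i+(-1)^j}{(j-1)!}\sum_{n,l\geq1}n^{j-1}l^iq^{nl}\quad\text{for }i\geq1 .
\]
For $j\geq2$ we have $G_{ij}\in Q_{i+j}$. This is clear if $i=0$ or if $i+j$ is odd. Otherwise $G_{ij}$ is a multiple of $(q\frac{d}{dq})^kE_{i+j-2k}$, with $k=\min(i,j-1)\geq1$.

Take $u=\tilde b$ in \eqref{eq:master}. The terms with $j=1$ vanish, since $G_{01}=0$ and $(D^i\tilde b)[0]=(\operatorname{ad}D)^i(D)=0$ for $i\geq1$. Also $\langle o(\tilde b[0]v)\rangle=\langle[x,o(v)]\rangle=0$. The coefficient of $t^m/m!$ now reads
\begin{equation}\label{eq:recursion}
T_{m+1}(v)=T_m(\tilde b[-1]v)-\sum_{i=0}^m\sum_{j\geq2}\binom mi\,G_{ij}\,T_{m-i}\bigl((D^i\tilde b)[j-1]v\bigr).
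\end{equation}
Note that $D^i\tilde b\in V_{[1]}$. So if $v\in V_{[p]}$, then $\tilde b[-1]v\in V_{[p+1]}$ and $(D^i\tilde b)[j-1]v\in V_{[p+1-j]}$. By induction on $m$,
\begin{equation}\label{eq:weight}
T_m(V_{[p]})\subset\sum_kQ_{m+p-k}\,T_0(V_{[k]}).
\end{equation}

We now use $C_2$-cofiniteness. Setting $t=0$ and replacing $u$ by $L[-1]u$ in \eqref{eq:master} gives Zhu's relation
\[
T_0(u[-2]v)=-\sum_{j\geq2}(j-1)E_j\,T_0(u[j-2]v).
\]
There is $N$ such that, for $k>N$, the space $V_{[k]}$ is spanned by vectors $u[-2]v$ with $u$ and $v$ homogeneous for $L[0]$. Applying Zhu's relation repeatedly, we may restrict the sum in \eqref{eq:weight} to $k\leq N$.

Let $\mathcal N\subset\CC((q))$ be the $Q$-module generated by the finite dimensional space $\sum_{k\leq N}T_0(V_{[k]})$, and let $\mathfrak m=(E_2,E_4,E_6)\subset Q$. Since $Q_j\subset\mathfrak m^s$ for $j\geq6s$, we have shown that $T_m(\wun)\in\mathfrak m^s\mathcal N$ for $m\geq N+6s$. If $\mu\neq0$, then \eqref{eq:power} gives
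\[
0\neq T_0(\wun)\in\bigcap_{s\geq0}\mathfrak m^s\mathcal N .
\]
But $\mathcal N$ is a finitely generated torsion free module over a Noetherian domain, and $\mathfrak m$ is a proper ideal. By Krull's intersection theorem the intersection is zero. Hence $\mu=0$.
\end{proof}

\begin{cor}\label{cor:a}
There is $a\in V_1$ such that $L_{-1}\eps=a_{-1}\eps$ in $K$.
\end{cor}
\begin{proof}
For any $a\in V_1$, both sides lie in $V_1^*$. For $b\in V_1$, formulae \eqref{eq:opp} and \eqref{eq:eps} give
\[
\langle L_{-1}\eps,b\rangle=\eps(L_1b),\qquad
\langle a_{-1}\eps,b\rangle=-\sum_{k\geq0}\frac1{k!}\,\eps\bigl((L_1^ka)_{1-k}b\bigr)=-(a,b).
\]
By Lemma \ref{lem:radical} and Proposition \ref{prop:trace}, the functional $b\mapsto\eps(L_1b)$ vanishes on the radical of the form. It therefore equals $-(a,\cdot)$ for some $a$.
\end{proof}

\subsection{The dualising object as a twist of the vacuum}

Fix $a$ as in Corollary \ref{cor:a}. For a ring $R$ of rational functions in $z$ which is closed under $\partial=d/dz$, the space $V_R=V\otimes R$ is a vertex algebra. Regarding its elements as $V$-valued functions, the product is
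\[
\bigl(Y(s,y)\tilde s\bigr)(z)=Y(s(z+y),y)\,\tilde s(z),
\]
with $s(z+y)$ expanded in non-negative powers of $y$. Let $O=\CC[z^{\pm1}]$. Both $\partial$ and
\[
A=(a\otimes z^{-1})_0=\sum_{k\geq0}(-1)^kz^{-1-k}a_k
\]
are derivations of $V_O$. The operator $H=L_0+\sum_{k\geq0}(-1)^ka_k$ preserves the finite dimensional spaces $\bigoplus_{n\leq p}V_n$. Since $z^{-L_0}a_kz^{L_0}=z^ka_k$, the equation $(\partial+A)s=0$ has the fundamental solution
\[
\Phi(z)=z^{L_0}z^{-H}.
\]
A priori, its matrix entries lie in the space $\tilde O=\spn\{z^\lambda(\log z)^j:\lambda\in\CC,\ j\geq0\}$.

\begin{lem}\label{lem:laurent}
For all $v\in V$ we have $Y_K(\Phi(z)v,z)\eps\in K[[z]]$ and $\Phi(z)^{\pm1}v\in V_O$.
\end{lem}
\begin{proof}
Put $s=\Phi(z)v$ and $F=Y_K(s(z),z)\eps$. The commutator formula gives $[a_{-1},Y_K(s,z)]=Y_K(As,z)$. Since $(L_{-1}-a_{-1})\eps=0$, we find
\[
\partial F=Y_K\bigl((L_{-1}-A)s,z\bigr)\eps=(L_{-1}-a_{-1})F .
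\]
Write $F=\sum_\lambda z^\lambda p_\lambda(\log z)$. The $p_\lambda$ are $K$-valued polynomials, which vanish for $\operatorname{Re}\lambda\ll0$. They satisfy $\lambda p_\lambda+p_\lambda'=(L_{-1}-a_{-1})p_{\lambda-1}$. By induction on $\operatorname{Re}\lambda$, the polynomial $p_\lambda$ is zero for $\lambda\notin\ZZ_{\geq0}$ and constant for $\lambda\in\ZZ_{\geq0}$. This proves the first claim.

Next we show that the $O$-linear map $V_O\to K((z))$, $s\mapsto Y_K(s(z),z)\eps$, is injective. Let $s\in V_O$, and suppose that $Y_K(s(z),z)w=0$ for some $w\in K$. By locality, for $u\in V$ the series $Y_K(s(z),z)Y_K(u,y)w\in K((z))((y))$ is annihilated by a power of $y-z$, so it is zero. Such vectors $w$ thus form a submodule. If $\eps$ is one of them, then $Y_K(s(z),z)=0$, as $K$ is simple. It follows that
\[
Y_K((\partial s)(z),z)=\partial\bigl(Y_K(s(z),z)\bigr)-[L_{-1},Y_K(s(z),z)]=0 .
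\]
Applying $z\partial$ repeatedly separates the powers of $z$ in $s$. So every coefficient of $s$ lies in the annihilator of $K$, which is a proper ideal of $V$. Hence $s=0$.

The space $\tilde O$ is a free $O$-module with a basis containing $1$. Expand $\Phi(z)v$ in this basis. By the first claim and injectivity, only the coefficient of $1$ is non-zero. So the entries of $z^{-H}$ are Laurent polynomials, and hence so are those of $z^H$.
\end{proof}

Now let $R=\CC[z,z^{-1},(z-1)^{-1}]$.

\begin{lem}\label{lem:auto}
The operator $\Delta(z)=\Phi(z)\Phi(z-1)^{-1}$ is an $R$-linear automorphism of the vertex algebra $V_R$.
\end{lem}
\begin{proof}
The space $U=\Phi(z)V$ is the kernel of the derivation $\partial+A$, so it is a vertex subalgebra of $V_O$. Consider the two maps $U\otimes R\to V_R$ which send $s\otimes f$ to $f(z)s(z)$ and to $f(z)s(z-1)$. They are $R$-linear homomorphisms of vertex algebras, by the formula for the product. They are bijective by Lemma \ref{lem:laurent}. The operator $\Delta$ is the composition of the first with the inverse of the second.
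\end{proof}

An $R$-linear automorphism $\Gamma$ of $V_R$ twists a weak module $M$ at each of the points $0$, $1$ and $\infty$, in the manner of Li \cite{Li97,Lipseudo}. The twists $M^{\Gamma,0}$, $M^{\Gamma,1}$ and $M^{\Gamma,\infty}$ have the same underlying space as $M$, and are defined by
\begin{align*}
Y_{M^{\Gamma,p}}(v,t)&=Y_M(\Gamma(p+t)v,t),\qquad p=0,1,\\
Y^{\opp}_{M^{\Gamma,\infty}}(v,z)&=Y_M^{\opp}(\Gamma(z)v,z).
\end{align*}
Here rational functions are expanded in $\CC((t))$ and in $\CC((z^{-1}))$, respectively.

To see that these are weak modules, recall that the Jacobi identity is equivalent to the following condition: for $u,v\in V$ and large $N$,
\begin{gather*}
(t_1-t_2)^N[Y_M(u,t_1),Y_M(v,t_2)]=0,\\
\bigl((t_1-t_2)^NY_M(u,t_1)Y_M(v,t_2)\bigr)\big|_{t_1=t_2+y}=y^NY_M(Y(u,y)v,t_2).
\end{gather*}
By the conjugation formulae of \cite[Section 5.2]{FHL}, the same condition for Laurent series in $z^{-1}$ characterises opposed field maps. The condition extends $R$-linearly from $V$ to $V_R$, and is therefore preserved by composition with $\Gamma$. Twisting by $\Gamma^{-1}$ undoes twisting by $\Gamma$. So $M$ and its twists have the same submodules.

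A \emph{block} for weak modules $(M_\infty,M_1,M_0)$ is a trilinear form $\phi$ on their product such that, for all $v\in V$ and $m_p\in M_p$, the series
\[
\phi(Y^{\opp}(v,z)m_\infty,m_1,m_0),\qquad\phi(m_\infty,Y(v,z-1)m_1,m_0),\qquad\phi(m_\infty,m_1,Y(v,z)m_0)
\]
are the expansions at $\infty$, $1$ and $0$ of a single element of $R$. This property also extends $R$-linearly from $V$ to $V_R$. Hence a block for $(M_\infty,M_1,M_0)$ is a block for $(M_\infty^{\Gamma,\infty},M_1^{\Gamma,1},M_0^{\Gamma,0})$. When the $M_p$ are modules, the defining property is the Jacobi identity for $P(1)$-intertwining maps. Blocks then correspond bijectively to intertwining operators $\iop$ of type $\binom{M_\infty'}{M_1,\,M_0}$, through $\phi(m_\infty,m_1,m_0)=\langle m_\infty,\iop(m_1,1)m_0\rangle$ \cite[Part III, Proposition 4.8]{HLZ}.

\begin{proof}[Proof of Theorem \ref{thm:c2}]
For $v\in V$, the function $\Phi(z-1)^{-1}v$ is regular at $z=0$. So $Y_K(\Delta(z)v,z)\eps\in K[[z]]$ by Lemma \ref{lem:laurent}. In $K^{\Delta,0}$ the vector $\eps$ is therefore annihilated by all modes $v_n$ with $n\geq0$. Such a vector defines a homomorphism $V\to K^{\Delta,0}$, $v\mapsto v_{-1}\eps$ \cite[Section 4.7]{LL}. Both sides are simple, so $K^{\Delta,0}\cong V$.

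The weak module $M=K^{\Delta,1}$ is simple, so it is a module by Theorem \ref{thm:finite}. The intertwining operator $\ee^{zL_{-1}}Y_M(v,-z)m$ of type $\binom{M}{M,\,V}$ gives a non-zero block for $(M',K^{\Delta,1},K^{\Delta,0})$. Twisting by $\Delta^{-1}$ gives a non-zero block for $(N,K,K)$, where $N=(M')^{\Delta^{-1},\infty}$. Again $N$ is simple, and so it is a module. We obtain a non-zero intertwining operator of type $\binom{N'}{K,\,K}$. Hence $K\fuse K\neq0$.

Put $W=(K\fuse K)'$, which lies in $\Ccat$ by Theorem \ref{thm:finite}. Applying \eqref{eq:gv} twice gives
\[
\Hom(W\fuse K,V)\cong\Hom(W\fuse K\fuse K,K)\cong\End(W)\neq0 .
\]
So condition (1) of Theorem \ref{thm:main} holds. Since $\Dcat$ is the category of all modules and is finite, the theorem follows.
\end{proof}

\begin{rmk}
Simplicity cannot be dropped from Theorem \ref{thm:c2}, apart from passing to finite direct sums, because the unit object of a finite rigid abelian monoidal category is semisimple \cite[Section 4.3]{EGNO}. Among the finite Grothendieck-Verdier categories that \cite{ALSW} attaches to $C_2$-cofinite vertex operator algebras, rigidity thus fails exactly when $V$ is not a direct sum of simple vertex operator algebras, as for $\mathcal W_{2,3}$.
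\end{rmk}

\end{document}
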